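\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\usepackage[hidelinks]{hyperref}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem*{conjecture*}{Conjecture}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\af}{\mathfrak{a}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\Log}{Log}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Li}{Li}
\DeclareMathOperator{\artanh}{artanh}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{The low-energy spectrum of the antiperiodic XXZ chain}
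\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the scaling limit of the spectrum of the XXZ spin chain with antiperiodic boundary conditions, for every anisotropy $-1<\Delta<1$. The energies, momenta and multiplicities are those of two copies of the tensor square of the twisted representation of the Heisenberg algebra, of lowest weight $1/16$. This proves a conjecture of Alcaraz, Baake, Grimm and Rittenberg from 1988. The proof accounts for every low-energy eigenstate and makes no assumption on its Bethe roots. As an application, we obtain the spectrum of the magnetic sector of the critical Ashkin--Teller chain, whose lowest scaling dimension is $1/8$ for all couplings in this range.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection*{Spin chains and Conformal Field Theory}
A critical quantum spin chain is expected to be described at low energies by a two-dimensional Conformal Field Theory (CFT). On a ring of $L$ sites, its lowest eigenvalues should have the form
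\begin{equation}\label{eq:Cardy}
Le_\infty+\frac{2\pi v_F}{L}\Big(h+\bar h-\frac{c}{12}\Big)+o(1/L),
\end{equation}
where $c$ is the central charge and $(h,\bar h)$ runs over the conformal weights of a sector of the CFT \cite{BCN,Aff}. The sector is selected by the way in which the ring is closed.

The basic interacting example is the XXZ chain, which acts on $(\C^2)^{\otimes L}$ by
\[
H_L:=-\sum_{j=1}^{L}\big(\sigma^x_j\sigma^x_{j+1}+\sigma^y_j\sigma^y_{j+1}-\Delta\,\sigma^z_j\sigma^z_{j+1}\big),
\qquad \Delta=\cos\gamma,\quad 0<\gamma<\pi .
\]
The corresponding CFT is the free boson, with $c=1$, and the constants in \eqref{eq:Cardy} are
\begin{equation}\label{eq:constants}
e_\infty=\cos\gamma-\frac{2\sin^2\gamma}{\gamma}\int_\R\frac{ds}{\cosh(\pi s/\gamma)\,(\cosh 2s-\cos\gamma)},
\qquad v_F=\frac{2\pi\sin\gamma}{\gamma}.
\end{equation}

\subsection*{The twisted sector}
The interaction has an $O(2)$ symmetry, and the ring can be closed with any element of $O(2)$. We close it with a reflection, that is, we impose the \emph{antiperiodic} boundary conditions
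\[
\sigma^x_{L+1}=\sigma^x_1,\qquad \sigma^y_{L+1}=-\sigma^y_1,\qquad \sigma^z_{L+1}=-\sigma^z_1 .
\]
The Hamiltonian then commutes with the twisted translation $U_L$, the permutation of the $\sigma^z$-basis which satisfies $U_L\sigma_j^aU_L^{-1}=\sigma^a_{j+1}$ for $1\le j\le L$.

A reflection changes the sign of the currents of the free boson, so that their modes become half-integral. The resulting twisted Heisenberg algebra has a single irreducible positive energy representation $\mathcal F$, see \cite[Sec.~9.5]{PS}. The multiplicities $\mu(h)$ of its conformal weights are given by
\begin{equation}\label{eq:character}
\sum_h\mu(h)q^h=q^{1/16}\prod_{n\ge1}\frac1{1-q^{\,n-1/2}}=q^{1/16}\prod_{m\ge1}\big(1+q^{m/2}\big).
\end{equation}

\begin{conjecture*}[Alcaraz--Baake--Grimm--Rittenberg \cite{ABGR}]
For all $-1<\Delta<1$, the low-energy spectrum of the antiperiodic XXZ chain is that of two copies of $\mathcal F\otimes\overline{\mathcal F}$. In particular, it is independent of $\Delta$.
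\end{conjecture*}

Part of this spectrum is the magnetic sector of the Ashkin--Teller chain \cite{KNK}. The conjecture therefore contains the Hamiltonian form of an older prediction: the magnetic dimension of the Ashkin--Teller model stays equal to $1/8$ along the critical line, although the other exponents vary \cite{KB}.

\subsection*{Earlier results}
The antiperiodic chain does not conserve the magnetization, so the usual Bethe ansatz does not apply to it. Batchelor, Baxter, O'Rourke and Yung found a functional equation for its eigenvalues \cite{BBOY}, and the completeness of this equation for generic inhomogeneous chains was established by separation of variables \cite{Nic,NT}. Niekamp, Wirth and Frahm solved the resulting equations numerically for the ground state up to $L=500$ and found agreement with the conjecture \cite{NWF}. At $\Delta=0$ the chain is a system of free fermions. For $\Delta\neq0$, we know of no proof of the conjecture even for the lowest level.

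More is known for other boundary conditions. For the periodic chain, \eqref{eq:Cardy} was derived from nonlinear integral equations in \cite{KBP,DdV}, under assumptions on the position of the Bethe roots. Kozlowski proved it for the particle-hole states with real roots below half filling \cite{Koz}. In the plane, the height function of the six-vertex model converges to the Gaussian free field in the range which corresponds to our $1/2\le\Delta\le1$ \cite{DKLM}, and the preprint \cite{OAI} treats the scaling limit of the Ashkin--Teller currents in Jordan domains. These results do not concern the spectrum of the antiperiodic chain.

\subsection*{Main results}
We prove the conjecture. Let us write
\[
X_L:=\frac{L}{2\pi v_F}\big(H_L-Le_\infty\big)+\frac1{12}.
\]

\begin{maintheorem}\label{thm:A}
Let $-1<\Delta<1$ and $K\in\R\setminus(\frac18+\frac12\Z)$. For all large $L$, the joint eigenvalues of $(X_L,U_L)$ with $X_L\le K$ are exactly
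\[
\Big(h+\bar h+o(1),\ \pm e^{2\pi i(h-\bar h)/L}\Big),\qquad h,\bar h\in\tfrac1{16}+\tfrac12\Z_{\ge0},\quad h+\bar h\le K,
\]
where each triple $(h,\bar h,\pm)$ accounts for $\mu(h)\mu(\bar h)$ eigenvalues. The statement holds uniformly for $\Delta$ in compact subsets of $(-1,1)$.
\end{maintheorem}

The critical Ashkin--Teller chain consists of two periodic Ising chains $\sigma,\tau$ on $N$ sites, with Hamiltonian
\[
H^{AT}_N:=-\sum_{n=1}^N\Big(\sigma^z_n\sigma^z_{n+1}+\tau^z_n\tau^z_{n+1}+\Delta\,\sigma^z_n\sigma^z_{n+1}\tau^z_n\tau^z_{n+1}
+\sigma^x_n+\tau^x_n+\Delta\,\sigma^x_n\tau^x_n\Big).
\]
Its \emph{magnetic sector} is the subspace on which $\prod_n\sigma^x_n=-1$ and $\prod_n\tau^x_n=1$.

\begin{maintheorem}\label{thm:B}
Let $-1<\Delta<1$. Let $x_1\le x_2\le\cdots$ list the numbers $h+\bar h$ with $h-\bar h\in\Z$, each pair $(h,\bar h)$ being repeated $\mu(h)\mu(\bar h)$ times. For every $n$, the $n$-th eigenvalue of $H_N^{AT}$ in the magnetic sector is
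\[
2Ne_\infty+\frac{\pi v_F}{N}\Big(x_n-\frac1{12}\Big)+o(1/N).
\]
In particular, the lowest level has $x_1=1/8$ for every $\Delta$.
\end{maintheorem}

Every eigenstate is encoded by a polynomial $Q$ which solves a quadratic equation. On a suitable line this equation is a sum of two squares, see \eqref{eq:squares}. We combine this positivity with the unitarity of the $R$-matrix to bound $Q$ in terms of the energy alone (Section \ref{sec:bound}). Liouville's theorem then shows that all low-energy states have the same behaviour for bounded spectral parameter (Section \ref{sec:limit}). The product of the Bethe equations over the roots in a half-plane can be written as an integral in that region, and its evaluation forces $h,\bar h\in\frac1{16}+\frac14\Z$ (Section \ref{sec:weight}). This step is a version of the dilogarithm computation of \cite{KBP,DdV} in which the complex roots need not be located. Finally, levels which are confined to a discrete set cannot move with $\Delta$, so they can be counted at $\Delta=0$ (Section \ref{sec:spectrum}). Continuation in $\Delta$ from the free fermion point goes back to Yang and Yang \cite{YY}.

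\subsection*{Outlook}
Our estimates degenerate at $\Delta=\pm1$. They also leave open the convergence of the torus partition function, for which one has to bound the number of levels below $K$ uniformly in $L$ as $K\to\infty$.

\section{Preliminaries}

We fix a compact interval $I\subset(0,\pi)$ containing $\pi/2$, and we take $\gamma\in I$ and $L\ge3$. The letters $c,C$ denote positive constants which depend only on $I$, and subscripts indicate further dependence. We write
\[
\eta=i\gamma,\qquad k=\pi/\gamma,\qquad \alpha=(\pi-\gamma)/2,\qquad\beta=(\pi+\gamma)/2,\qquad u=v+iy .
\]
For a function $F$, we set
\[
F^\pm(u)=F(u\pm\eta/2),\quad F^{\pm\pm}(u)=F(u\pm\eta),\quad \widetilde F(u)=F(u+i\pi),\quad F^*(u)=\overline{F(\bar u)} .
\]
We denote by $\Log$ the principal logarithm, by $a_+$ the positive part of a real number $a$, and we put $\log_+a=(\log a)_+$.

\subsection{The transfer matrix}
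Given $\xi\in\R^L$, we define
\begin{gather*}
\mathcal L_j(u):=2e^{-u}\begin{pmatrix}\sinh(u+\eta\sigma_j^z/2)&\sinh\eta\;\sigma_j^-\\ \sinh\eta\;\sigma^+_j&\sinh(u-\eta\sigma_j^z/2)\end{pmatrix},\\
t_\xi(u):=\tr\big(\sigma^x\mathcal L_L(u-\xi_L)\cdots\mathcal L_1(u-\xi_1)\big),\qquad
\psi_\xi(u):=\prod_{j=1}^L\big(1-e^{2(\xi_j-u)}\big).
\end{gather*}
We omit $\xi$ when it is zero. The operator $t_\xi(u)$ is an odd polynomial in $e^{-u}$ of degree at most $2L-1$. We use three standard facts, see \cite{BBOY,Nic,CYSW}. First, the operators $t_\xi(u)$ commute for fixed $\xi$. Second,
\begin{equation}\label{eq:inversion}
t_\xi(\xi_j+\eta/2)\,t_\xi(\xi_j-\eta/2)=-\psi_\xi(\xi_j+\eta)\,\psi_\xi(\xi_j-\eta),\qquad 1\le j\le L.
\end{equation}
Third, $t(\eta/2)$ is invertible and, with antiperiodic boundary conditions,
\begin{equation}\label{eq:logder}
2\sinh\eta\,\big(t(\eta/2)^{-1}t'(\eta/2)+L\big)-L\Delta=\sum_{j=1}^L\big(\sigma^x_j\sigma^x_{j+1}+\sigma^y_j\sigma^y_{j+1}+\Delta\,\sigma^z_j\sigma^z_{j+1}\big).
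\end{equation}
The operator \eqref{eq:logder} is unitarily equivalent to $H_L$. To see this, conjugate by $\prod_{j\text{ odd}}\sigma_j^z$ and, if $L$ is odd, also by the rotation of all the spins by $\pi/2$ about the $z$-axis.

\begin{lemma}\label{lem:unitary}
For $v\in\R$, the operator $t_\xi(v)$ is anti-Hermitian, and $\|t(v+\eta/2)\|\le2|\psi(v+\eta)|$.
\end{lemma}
\begin{proof}
Taking the adjoint of each entry of $\mathcal L_j(v)$ amounts to conjugating this matrix by $\sigma^y$, and $\sigma^y\sigma^x\sigma^y=-\sigma^x$. This gives the first claim. The operator $\mathcal L_j(v+\eta/2)$ on $\C^2\otimes\C^2$ is $|1-e^{-2(v+\eta)}|$ times a unitary, and the trace of a unitary over a factor $\C^2$ has norm at most $2$.
\end{proof}

\subsection{The polynomial $Q$}
Let $Q$ be a polynomial in $e^{-u}$ of degree at most $L$, with constant term $1$, which satisfies
\begin{equation}\label{eq:wronskian}
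Q^+\widetilde Q^-+\widetilde Q^+Q^-=2\psi_\xi .
\end{equation}
Then $T=T_Q:=\frac12(\widetilde Q^{++}Q^{--}-Q^{++}\widetilde Q^{--})$ is an odd polynomial in $e^{-u}$ of degree at most $2L-1$. Substituting \eqref{eq:wronskian} and expanding, we find
\begin{align}
TQ&=\psi_\xi^+Q^{--}-\psi_\xi^-Q^{++},\label{eq:TQ}\\
T^+T^-+\psi_\xi^{++}\psi_\xi^{--}&=\tfrac12\psi_\xi\cdot\Big(Q(u+\tfrac{3\eta}2)\widetilde Q(u-\tfrac{3\eta}2)+\widetilde Q(u+\tfrac{3\eta}2)Q(u-\tfrac{3\eta}2)\Big).\label{eq:TT}
\end{align}
For generic parameters, the next result is essentially contained in \cite{BBOY,NT}. We include a proof because we need it for $\xi=0$ and for all $\gamma$.

\begin{proposition}\label{prop:Q}
Every joint eigenvalue of the operators $t(u)$ equals $T_Q(u)$ for a solution $Q$ of \eqref{eq:wronskian} with $\xi=0$ and $Q^*=Q$.
\end{proposition}
\begin{proof}
Suppose first that $\gamma/\pi$ is irrational and that $\xi\in\R^L$ is generic. The left-hand side of \eqref{eq:wronskian} defines a homogeneous quadratic map from the polynomials of degree at most $L$ to the even polynomials of degree at most $2L$. Looking at the lowest term shows that it vanishes only at $Q=0$. Hence it is a finite map of degree $2^{L+1}$, and \eqref{eq:wronskian} has $2^L$ distinct solutions with constant term $1$. Since $\sin n\gamma\ne0$ for $n\ge1$, Equation \eqref{eq:TQ} determines the coefficients of $Q$ recursively from $T$. We thus obtain $2^L$ distinct polynomials $T_Q$.

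By \eqref{eq:TT}, all of these solve the $L$ quadratic equations \eqref{eq:inversion} for the $L$ coefficients of $T$. This system has no solution at infinity, because a nonzero odd polynomial in $e^{-u}$ of degree at most $2L-1$ cannot vanish at $L$ points with distinct real parts. By B\'ezout's theorem it has at most $2^L$ solutions. So every eigenvalue $T$ of $t_\xi$ is of the form $T_Q$. By Lemma \ref{lem:unitary} we have $T^*=-T$. Then $Q^*$ also solves \eqref{eq:TQ}, and therefore $Q^*=Q$.

For general $\gamma$ and $\xi=0$, we approximate the parameters by generic ones. Along a subsequence, the orthonormal joint eigenbases converge. So do the polynomials $Q$, which stay bounded because the quadratic map has no nontrivial zero for any $\gamma$.
\end{proof}

\subsection{Removing the extensive part}
From now on $\xi=0$. We define
\[
\rho(v):=\frac1{2\gamma\cosh kv},\quad \lambda(u):=\Log(1-e^{-2u}),\quad P(u):=\int_\R\rho(s)\lambda(u-s)\,ds,\quad \zeta(u):=-2i\arctan e^{-ku}.
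\]
We refer to the lines $y\in\pi\Z$ as the \emph{cuts}. The function $P$ is holomorphic off the cuts and satisfies $\widetilde P=P=P^*$. Its real part is continuous and subharmonic on $\C$, with Riesz measure $\rho(v)dv$ on each cut. Moreover,
\begin{equation}\label{eq:jump}
P(v+i0)-P(v-i0)=2\pi i\int_v^\infty\rho(s)\,ds=-\zeta(v).
\end{equation}
The function $\zeta$ is holomorphic on the half-plane $v>0$, where $\zeta(u+\eta)=-\zeta(u)$. It is also holomorphic on the strip $S:=\{|y|<\gamma/2\}$, where
\begin{equation}\label{eq:rezeta}
\Re\zeta(u)=-\artanh\frac{\sin ky}{\cosh kv}.
\end{equation}
The Fourier transform of $\rho$ at frequency $p$ is $1/(2\cosh(\gamma p/2))$, so $P^++P^-=\lambda$ for $\gamma/2<y<\pi-\gamma/2$. Continuing this identity with the help of \eqref{eq:jump}, we obtain
\begin{equation}\label{eq:PP}
P^++P^-=\lambda+\sum_{m\in\Z}\zeta(u-im\pi-\eta/2)\,\one_{|y-m\pi|<\gamma/2}\qquad(v>0).
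\end{equation}

By \eqref{eq:jump}, the function $P^{++}+P^{--}$ continues holomorphically from the real axis to a neighbourhood of $\overline S$. We call the continuation $\kappa$. For $0\le y\le\gamma/2$ it equals $P^{++}+P^{--}+\zeta(u+\eta-i\pi)\one_{y>\pi-\gamma}$. In the same range, we set
\[
\omega(u):=\zeta(u)-\zeta(u+\eta-i\pi)\,\one_{y>\pi-\gamma}.
\]
Equation \eqref{eq:rezeta} shows that
\begin{equation}\label{eq:omega}
\Re\omega(u)\le-c\,y\,\rho(v)\qquad(0\le y\le\gamma/2).
\end{equation}
Applying \eqref{eq:PP} at $u\pm\eta/2$ and continuing analytically in $v$, we get
\begin{equation}\label{eq:psipm}
\psi^+=e^{L(\kappa+P-P^{--})},\qquad \psi^-=e^{L(\kappa+P-P^{++}+\omega)}\qquad(0<y\le\gamma/2).
\end{equation}
Here and below, values on a cut are understood as one-sided limits.

\begin{definition}
Let $Q=Q^*$ be a solution of \eqref{eq:wronskian}. We put
\[
A:=Qe^{-LP},\qquad f:=-iT_Qe^{-L\kappa},\qquad x(Q):=\frac1{12}+\frac{L}{2\pi k}\,\partial_y\log|f|(\eta/2),
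\]
and we say that $Q$ is \emph{admissible} if $|f|\le2$ on $\overline S$.
\end{definition}

We have $A^*=A$ and $f^*=f$, and $|A|$ is continuous and bounded on $\C$. By \eqref{eq:psipm}, $|e^{L\kappa}|=|\psi^+|$ on the line $y=\gamma/2$. Hence, on the real axis,
\begin{equation}\label{eq:ff}
|f^+|^2=f^+f^-=-\frac{T^+T^-}{\psi^{++}\psi^{--}} .
\end{equation}
By \eqref{eq:TT}, the function $f^+f^--1$ vanishes to order $L$ at $0$. In particular $|f(\eta/2)|=1$, and $x(Q)$ is well defined.

In terms of $A$ and $f$, Equation \eqref{eq:TQ} becomes
\begin{equation}\label{eq:TQnorm}
ifA=A^{--}-e^{L\omega}A^{++}\qquad(0\le y\le\gamma/2).
\end{equation}
On the line $y=\pi/2$, each of the two terms of \eqref{eq:wronskian} is the product of a number and its conjugate. Since $2\Re P(v+i\alpha)=2\Re P(v+i\beta)=\lambda(v+i\pi/2)$, we obtain
\begin{equation}\label{eq:squares}
|A(v+i\alpha)|^2+|A(v+i\beta)|^2=2\qquad(v\in\R).
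\end{equation}

\begin{lemma}\label{lem:admissible}
Every eigenvalue of $X_L$ equals $x(Q)$ for an admissible $Q$. If $Q$ is admissible, then so are $\widetilde Q$ and the multiple of $e^{-Lu}Q(-u)$ with constant term $1$. These two operations preserve $x(Q)$, and they replace $f(u)$ by $-f(u)$ and by $\pm f(-u)$ respectively.
\end{lemma}
\begin{proof}
Take $Q$ as in Proposition \ref{prop:Q}. Lemma \ref{lem:unitary} gives $|f|\le2$ on $\partial S$. As $\Re\kappa=2(-v)_++O(1)$, the function $f$ tends to $0$ at both ends of $S$. So $|f|\le2$ on $\overline S$. By \eqref{eq:logder}, the corresponding eigenvalue of $H_L$ is
\[
L\big(2\sinh\eta\,(1+\kappa'(\eta/2))-\Delta\big)+2i\sin\gamma\;f'(\eta/2)/f(\eta/2).
\]
Equation \eqref{eq:psipm} gives $1+\kappa'(\eta/2)=\coth\eta+P'(-\eta/2)-P'(\eta/2)$, and with this the first term is $Le_\infty$. The second term is then real, so it equals $2\sin\gamma\;\partial_y\log|f|(\eta/2)$. This proves the first claim. The others follow by substitution, using that the leading coefficient of $Q$ is $\pm1$ by \eqref{eq:wronskian} and that $\kappa(-u)=\kappa(u)+2u$.
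\end{proof}

\section{Bounding a state by its energy}\label{sec:bound}

In this section we show that a bound on $x(Q)$ implies bounds on $A$ and $f$ which are independent of $L$, see Proposition \ref{prop:bound}. We first bound $A$ in terms of $f$, and then $f$ in terms of $A$. The two estimates close because the first one involves a square root.

Fix an admissible $Q$, and define
\[
W:=\log\max\big(|A|,|\widetilde A|\big),\qquad M:=1+\sup_{t\in\R}\int_t^{t+1}W(v)_+\,dv<\infty .
\]
The function $W$ is even and $\pi$-periodic in $y$, and it is subharmonic off the cuts. Since $|\widetilde A(v+i\alpha)|=|A(v+i\beta)|$, Equation \eqref{eq:squares} gives
\begin{equation}\label{eq:Wlines}
0\le W\le\tfrac12\log2\qquad\text{on the lines $y=\alpha$ and $y=\beta$.}
\end{equation}
Let $g_1$ be the Poisson integral in $S$ of the boundary values of $\log_+|f|$, and let $g_2:=g_1-\log|f|$. Both are non-negative and superharmonic on $S$. For such a function $g$, we write
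\[
Dg:=\liminf_{s\downarrow0}\frac{g(\eta/2-is)}{s}.
\]
The function $\log_+|f^+(v)|$ is $O(|v|^L)$ at $0$, so we may differentiate the Poisson kernel to get
\begin{equation}\label{eq:Dg}
Dg_1\le C\int_\R(1+v^{-2})\,\rho(v)\log_+|f^+(v)|\,dv,\qquad Dg_2=Dg_1+\frac{2\pi k}{L}\Big(x(Q)-\frac1{12}\Big).
\end{equation}

\begin{lemma}\label{lem:harnack}
Let $g\ge0$ be superharmonic on $S$. For all $t\in\R$ and $|y|<\gamma/2$,
\[
\int_t^{t+1}g(v+iy)\,dv\le C\,Dg/\rho(t).
\]
\end{lemma}
\begin{proof}
By the Riesz--Martin representation and Fatou's lemma, it is enough to treat Green functions, Poisson kernels and the two functions $\Re e^{\pm ku}$. Consider the Green function with a pole $u_0$ at distance $d$ from $\partial S$. The integral is at most $Cde^{-k|t-\Re u_0|}$, while $Dg\ge cde^{-k|\Re u_0|}$. For the Poisson kernel of $u_0\in\partial S$, the same bounds hold without the factor $d$. The remaining case is immediate.
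\end{proof}

\begin{lemma}\label{lem:W}
Let $0<\delta\le1$. Then $W\le C_\delta M$ at distance at least $\delta$ from the cuts, and
\begin{equation}\label{eq:Wpoint}
W(u)\le C\delta L\rho(v)+C_\delta M\qquad(u\in\C).
\end{equation}
Furthermore, $M\le C+C\sqrt{L\,Dg_2}$.
\end{lemma}
\begin{proof}
On the strip $0<y<\beta$, the bounded subharmonic function $W_+$ is at most the Poisson integral of its boundary values. The lower boundary has harmonic measure $1-y/\beta$, and on the upper one we use \eqref{eq:Wlines}. Hence
\begin{equation}\label{eq:Wint}
\int_t^{t+1}W(v+iy)_+\,dv\le C+\Big(1-\frac{|y|}\beta\Big)M\qquad(|y|\le\beta).
\end{equation}
Since $\beta>\pi/2$, this range of $y$ covers a full period. The same majorization gives the first claim.

The function $W+L\Re P=\log\max(|Q|,|\widetilde Q|)$ is subharmonic on $\C$. The mean of $\Re P$ over the disc $B(u,\delta)$ exceeds $\Re P(u)$ by at most $C\delta\rho(v)$, by the description of its Riesz measure. Therefore
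\begin{equation}\label{eq:mean}
W(u)_+\le C\delta L\rho(v)+\frac1{\pi\delta^2}\int_{B(u,\delta)}W_+ .
\end{equation}
Together with \eqref{eq:Wint}, this proves \eqref{eq:Wpoint}.

We now estimate $\int_t^{t+1}W(v)_+\,dv$ in two ways. Taking $\delta=1$ in \eqref{eq:mean} and using \eqref{eq:Wint}, we see that it is at most
\[
C+CL\rho(t)+(1-c)M.
\]
On the other hand, \eqref{eq:TQnorm} gives $|fA|\le2|A^{++}|$ on the real axis, and the same holds for $\widetilde A$. So $W(v)_+\le\log2+g_2(v)+W(v+\eta)_+$. As $\gamma<\beta$, Lemma \ref{lem:harnack} and \eqref{eq:Wint} bound the integral by
\[
C+C\,Dg_2/\rho(t)+(1-\gamma/\beta)M .
\]
For each $t$, the smaller of $L\rho(t)$ and $Dg_2/\rho(t)$ is at most $\sqrt{L\,Dg_2}$. The last claim follows by taking the supremum over $t$.
\end{proof}

\begin{lemma}\label{lem:g1}
We have $L\,Dg_1\le CM$.
\end{lemma}
\begin{proof}
The polynomial $T$ has degree less than $2L$ in $e^{-u}$ and is bounded by $C^L$ on $[-1,1]$. By the Bernstein--Walsh inequality, it is exponentially bounded in $L$ on every compact set. Schwarz's lemma and \eqref{eq:ff} then give $\big||f^+(v)|^2-1\big|\le(C|v|)^L$ near $0$. Hence a small fixed neighbourhood of $0$ contributes at most $C2^{-L}$ to the integral in \eqref{eq:Dg}. Outside it, the factor $1+v^{-2}$ is bounded.

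On the line $y=\gamma/2$ we have $|A^{--}|=|A|$. At each point of this line, we apply \eqref{eq:TQnorm} to whichever of $Q$ and $\widetilde Q$ has the larger modulus. Using \eqref{eq:omega}, and \eqref{eq:Wpoint} with a small fixed $\delta$, we find
\[
|f^+(v)|\le1+\exp\big(-cL\rho(v)+V(v+\eta/2)\big),\qquad V:=C_1M-W,
\]
where $C_1$ depends only on $I$. We take $C_1$ so large that $V\ge0$ on a strip whose interior contains the lines $y=\gamma/2$ and $y=\alpha$ and whose closure avoids the cuts. There $V$ is superharmonic, and $V\le C_1M$ on the line $y=\alpha$ by \eqref{eq:Wlines}. The value of a non-negative superharmonic function at one point bounds its harmonic part and its Riesz mass on compact sets, and the logarithmic kernel is square integrable on segments. Therefore
\[
\int_t^{t+1}V(v+\eta/2)^2\,dv\le CM^2 .
\]
Distinguishing whether $V\le cL\rho/2$ or not, and using $|f|\le2$ in the second case, we get $\log_+|f^+|\le C(1+(V^+)^2)/(L\rho)^2$. Thus
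\[
L\int_\R\rho(v)\log_+|f^+(v)|\,dv\le C\sum_{t\in\Z}L\rho(t)\min\Big(1,\frac{M^2}{L^2\rho(t)^2}\Big)\le CM,
\]
because $\rho(t)$ decreases geometrically in $|t|$.
\end{proof}

\begin{proposition}\label{prop:bound}
Let $Q$ be admissible with $x(Q)\le K$. Then $M\le C_K$, and
\[
\int_t^{t+1}L\,\big|\log|f(v+iy)|\big|\,dv\le C_K\cosh kt\qquad(t\in\R,\ |y|<\gamma/2).
\]
\end{proposition}
\begin{proof}
Lemma \ref{lem:g1} and \eqref{eq:Dg} give $L\,Dg_2\le C(M+|K|)$. By Lemma \ref{lem:W} we have $M\le C+C\sqrt{M+|K|}$, so $M\le C_K$. Then $L\,Dg_1$ and $L\,Dg_2$ are bounded. We conclude by Lemma \ref{lem:harnack}, since $\big|\log|f|\big|\le g_1+g_2$.
\end{proof}

\section{The limit of a low-energy sequence}\label{sec:limit}

By a \emph{low-energy sequence} we mean a sequence of admissible polynomials $Q$, with $L\to\infty$ and $\gamma\in I$ allowed to vary, along which $x(Q)$ is bounded above. In this section we identify the limits of $A$ and of $L\log f$. We pass to subsequences freely. In particular we assume that $\gamma$ converges, and limits on $\overline S$ are taken in the variable $ku$, in which the strip is fixed.

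\begin{proposition}\label{prop:limit}
Consider a low-energy sequence. After passing to a subsequence and possibly replacing $Q$ by $\widetilde Q$, the following holds.
\begin{enumerate}
\item On the strip $0<y<\pi$, the function $A$ converges locally uniformly to a constant $a$ with $a^2=-i$.
\item The functions $e^{L\omega}A^{++}$ and $e^{L\omega}\widetilde A^{++}$ are exponentially small in $L$ on compact subsets of $\{0<y\le\gamma/2\}$.
\item There are $\varepsilon,\bar\varepsilon\in\R$ such that, uniformly on compact subsets of $\overline S$,
\[
L\Log f(u)\longrightarrow-2\pi\big(\varepsilon e^{ku}+\bar\varepsilon e^{-ku}\big).
\]
Moreover, $x(Q)\to\varepsilon+\bar\varepsilon+\frac1{12}$.
\end{enumerate}
\end{proposition}
\begin{proof}
Statement (2) follows from \eqref{eq:omega} and \eqref{eq:Wpoint} with $\delta$ small, as $M$ is bounded.

The functions $f$ are uniformly bounded. By Proposition \ref{prop:bound}, any limit of them on $S$ has modulus $1$, and it is real on $\R$. So we may assume that $f\to1$ on $S$. By Lemma \ref{lem:W}, we may also assume that $A$ converges on $0<y<\pi$ to a holomorphic function $A_\infty$ which is bounded on every closed substrip. By (2), the limit of \eqref{eq:TQnorm} is
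\[
iA_\infty(u)=\overline{A_\infty(\bar u+\eta)}\qquad(0<y<\gamma/2).
\]
Hence $e^{i\pi/4}A_\infty$ is real on the line $y=\gamma/2$. We repeat this for $\widetilde Q$, for which $f\to-1$ and $\widetilde A(u)=\overline{A(\bar u+i\pi)}$. We find that $e^{i\pi/4}A_\infty$ is also real on the line $y=\pi-\gamma/2$. By Schwarz reflection it extends to a bounded entire function, so it is a real constant. This constant is $\pm1$ by \eqref{eq:squares}, which proves (1).

By (1), (2) and \eqref{eq:TQnorm}, the convergence $f\to1$ is uniform on compact subsets of the closed strip, and $|f^+|-1$ is exponentially small on compact real intervals. The function $f^+f^--1$ is exponentially bounded on a fixed complex neighbourhood of such an interval, as in the proof of Lemma \ref{lem:g1}. By the two-constants theorem, it is exponentially small on a smaller neighbourhood. Therefore the boundary values of $L\log|f|$ tend to zero locally, together with all their derivatives.

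On any compact part of $\overline S$, the functions $L\log|f|$ are eventually harmonic, and they are bounded in $L^1$ by Proposition \ref{prop:bound}. By boundary regularity, a subsequence converges smoothly on compact subsets of $\overline S$. The limit is harmonic, vanishes on $\partial S$, and is $O(\cosh kv)$. Expanding it in a Fourier series in $y$, we see that it is a real linear combination of $\Re e^{ku}$ and $\Re e^{-ku}$. Since $\Log f$ is real on $\R$, the first part of (3) follows. The second part is obtained by taking the normal derivative at $\eta/2$.
\end{proof}

\section{Finding the weight $1/16$}\label{sec:weight}

The aim of this section is to show that the numbers $h=\varepsilon+\frac1{24}$ and $\bar h=\bar\varepsilon+\frac1{24}$ lie in $\frac1{16}+\frac14\Z$. We first attach to $Q$ an integral $J$ over a vertical line, which lies in $2\pi^2\Z$ for every $L$. We then compute $J$ from Proposition \ref{prop:limit}.

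Fix $v_0>0$, and write $\oint$ for the integral from $v_0$ to $v_0+2\pi i$ along the line $v=v_0$. We consider continuous, piecewise smooth functions $p$ on this line for which $p(u+2\pi i)-p(u)$ is constant. The bilinear form
\[
B(p,q):=\oint(p^{++}-p^{--})\,dq
\]
is symmetric, as one sees by writing each function as a linear function plus a periodic one and integrating by parts. We define
\[
J(p):=\tfrac12B(p,p)+\oint\vartheta\,dp,\qquad \vartheta:=L(\lambda^--\lambda^+).
\]

\subsection{The product of the Bethe equations}

\begin{lemma}\label{lem:integer}
Let $Q$ solve \eqref{eq:wronskian} and have no zero on the line $v=v_0$. If $p$ is a continuous logarithm of $Q$ on this line, then $J(p)\in2\pi^2\Z$.
\end{lemma}
\begin{proof}
Write $Q=\prod_{j=1}^L(1-e^{u_j-u})$, where $\Re u_j>v_0$ exactly for $j\le r$. For such $j$ we have $Q(u_j\pm\eta)\ne0$, since otherwise \eqref{eq:wronskian} would give a zero of $\psi$ with positive real part. By \eqref{eq:TQ}, the function $e^\vartheta Q^{++}/Q^{--}$ takes the value $1$ at $u_j$.

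We multiply these $r$ equations. The factors which involve two roots with indices $j,l\le r$ give
\[
\prod_{j,l\le r}\frac{1-e^{u_l-u_j-\eta}}{1-e^{u_j-u_l+\eta}}=(-1)^re^{-r^2\eta}.
\]
Let $q_1:=\sum_{j\le r}\Log(1-e^{u-u_j})$, $q_2:=\sum_{j>r}\Log(1-e^{u_j-u})$ and $F:=q_2^{++}-q_2^{--}+\vartheta$. We obtain
\[
-r^2\eta+\sum_{j\le r}F(u_j)\in i\pi\Z .
\]
Up to a constant, $p=-ru+q_1+q_2$. The function $q_1$ contains only positive powers of $e^u$, while $q_2$ and $\vartheta$ contain only negative ones. By the symmetry of $B$ and the residue theorem,
\[
J(p)=2\pi i\,r^2\eta+\oint F\,dq_1=-2\pi i\Big(-r^2\eta+\sum_{j\le r}F(u_j)\Big)\in2\pi^2\Z.\qedhere
\]
\end{proof}

\subsection{The extensive part of $J$}
Put $Z:=L\zeta$. By \eqref{eq:jump}, the function $p_0:=LP+Z(v_0)\lfloor y/\pi\rfloor$ is continuous on the line $v=v_0$. Subtracting the two instances of \eqref{eq:PP} at $u\pm\eta/2$, we get
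\begin{equation}\label{eq:Y}
Y:=p_0^{++}-p_0^{--}+\vartheta=\sum_{m\in\Z}\big(Z(u-im\pi)+Z(v_0)\big)\one_{|y-m\pi|<\gamma}.
\end{equation}
Each summand is continuous, because $Z(v_0\pm\eta)=-Z(v_0)$.

\begin{lemma}\label{lem:p0}
We have $J(p_0)=2Z(v_0)^2$.
\end{lemma}
\begin{proof}
We regard $p_0$ and $\vartheta$ as functions of $y$ which depend on the parameter $v_0$. The first variation of $J$ in a direction $(\dot p,\dot\vartheta)$ is $\oint Y\,d\dot p+\oint\dot\vartheta\,dp_0$. Since $Y$ is continuous, this formula also applies, as a Stieltjes integral, when $\dot p$ has jumps. The variation vanishes in the direction $(\partial_yp_0,\partial_y\vartheta)$, because $J$ is invariant under simultaneous translation of $p_0$ and $\vartheta$. Now
\[
\partial_{v_0}p_0=-i\partial_yp_0+Z'(v_0)\lfloor y/\pi\rfloor,\qquad\partial_{v_0}\vartheta=-i\partial_y\vartheta .
\]
It follows that
\[
\frac{d}{dv_0}J(p_0)=Z'(v_0)\big(Y(v_0)+Y(v_0+i\pi)\big)=4Z'(v_0)Z(v_0).
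\]
Both $J(p_0)$ and $Z(v_0)$ tend to zero as $v_0\to\infty$, and the claim follows.
\end{proof}

\subsection{The finite part of $J$}

\begin{theorem}\label{thm:weights}
In Proposition \ref{prop:limit}, we have $\varepsilon,\bar\varepsilon\in\frac1{48}+\frac14\Z$. Consequently, every low-energy sequence has a subsequence along which $x(Q)$ converges to a point of $\frac18+\frac14\Z$.
\end{theorem}
\begin{proof}
The reflection $u\mapsto-u$ of Lemma \ref{lem:admissible} exchanges $\varepsilon$ and $\bar\varepsilon$, so we only need to treat $\varepsilon$. For large $L$ we can choose $v_0\in[1,2]$ with $Z(v_0)\in2\pi i\Z$. We work on the line $v=v_0$, on which $A$ is then continuous and $e^{p_0}=e^{LP}$. Limits of integration refer to the variable $y$.

\emph{Behaviour near the cuts.} Set $\af:=-e^{L\omega}A^{++}/A^{--}$, so that \eqref{eq:TQnorm} reads
\begin{equation}\label{eq:ratio}
\frac{A}{A^{--}}=\frac{1+\af}{if}\qquad(0\le y\le\gamma/2).
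\end{equation}
Fix $\delta>0$ smaller than $\frac14\min(\gamma,\pi-\gamma)$ for all $\gamma\in I$. By Proposition \ref{prop:limit}, the function $\af$ is exponentially small for $\delta\le y\le\gamma/2$. For $0\le y\le\delta$ we have $\af=ie^{Z+\chi}$, where $\chi$ is holomorphic, is imaginary on $\R$, and tends to zero with its derivative. Here we used that $-a/\bar a=i$. Since $Z(v_0+iy)=Z(v_0)-L|\zeta'(v_0)|y+O(Ly^2)$, it follows that
\[
\af(v_0)\to i,\qquad|\af|\le e^{-cLy},\qquad |\af'|\le CL|\af|,\qquad|1+\af|\ge c\qquad(0\le y\le\delta).
\]
The same holds for $\widetilde Q$, with $-i$ in place of $i$ and $-f$ in place of $f$. Together with Proposition \ref{prop:limit}(1) and $A^*=A$, this shows that $A$ has no zero on the line.

Let $b$ be a continuous logarithm of $A$. Then $p_0+b$ is a logarithm of $Q$, and
\[
J(p_0+b)=J(p_0)+\oint Y\,db+\tfrac12B(b,b).
\]
By Lemmas \ref{lem:integer} and \ref{lem:p0}, we conclude that
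\begin{equation}\label{eq:congruence}
\oint Y\,db+\tfrac12B(b,b)\in2\pi^2\Z .
\end{equation}
We will also use that $b(\bar u)-\overline{b(u)}$ is constant, which holds because $A^*=A$.

\emph{The quadratic term.} At distance at least $\delta$ from the cuts, $b'$ tends to zero uniformly. By \eqref{eq:ratio} and the bounds on $\af$, the total variation of $b$ over $0\le y\le\delta$ is bounded, and its increment there tends to $-\Log(1+i)$. By symmetry, the increment of $b$ over $|y|\le\delta$ tends to $-\Log(1+i)+\Log(1-i)=-i\pi/2$. Hence $b^{++}-b^{--}\to-i\pi/2$ uniformly for $|y|\le\delta$. At the cut $y=\pi$, both limits are $+i\pi/2$. Therefore
\begin{equation}\label{eq:quadratic}
\tfrac12B(b,b)\longrightarrow\tfrac12\Big(\big(-\tfrac{i\pi}2\big)^2+\big(\tfrac{i\pi}2\big)^2\Big)=-\frac{\pi^2}4 .
\end{equation}

\emph{The linear term.} Using \eqref{eq:Y} and integrating by parts, we find
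\[
\oint Y\,db=-\int_{-\gamma}^{\gamma}b\,dZ-\int_{-\gamma}^{\gamma}\widetilde b\,dZ .
\]
We fold the outer parts of the first integral with $Z(u\pm\eta)=-Z(u)$, and then use $Z^*=-Z$. This gives
\[
\int_{-\gamma}^{\gamma}b\,dZ=\int_0^{\gamma/2}(b-b^{--})\,dZ+\int_{-\gamma/2}^0(b-b^{++})\,dZ=2\Re\int_0^{\gamma/2}(b-b^{--})\,dZ .
\]
By \eqref{eq:ratio}, we have $b-b^{--}=s+\Log(1+\af)-\Log f$ for a constant $s\in\frac{i\pi}2\Z$. We treat the three terms in turn.

Since $Z(v_0+\eta/2)$ is real, the constant contributes $-2sZ(v_0)\in2\pi^2\Z$.

For $0\le y\le\delta$ we have $dZ=d\af/\af-d\chi$, and for larger $y$ the function $\af$ is exponentially small. So, in terms of the dilogarithm $\Li_2$,
\[
2\Re\int_0^{\gamma/2}\Log(1+\af)\,dZ=2\Re\Li_2\big(-\af(v_0)\big)+o(1)\longrightarrow2\Re\Li_2(-i)=-\frac{\pi^2}{24}.
\]

Finally, $\zeta'(u)=2ik\sum_{n\ge0}(-1)^ne^{-(2n+1)ku}$, and $e^{-2nku}$ integrates to zero over $|y|\le\gamma/2$ when $n\ne0$. By Proposition \ref{prop:limit}(3),
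\[
2\Re\int_0^{\gamma/2}\Log f\,dZ=\int_{-\gamma/2}^{\gamma/2}L\Log f\,d\zeta\longrightarrow-2\pi\varepsilon\cdot2ik\cdot i\gamma=4\pi^2\varepsilon .
\]
The integral of $\widetilde b$ gives the same result modulo $2\pi^2\Z$, because the sign of $f$ is absorbed in $s$ and $\Re\Li_2(i)=\Re\Li_2(-i)$. Hence
\begin{equation}\label{eq:linear}
\oint Y\,db\longrightarrow\frac{\pi^2}{12}+8\pi^2\varepsilon\pmod{2\pi^2\Z}.
\end{equation}

Inserting \eqref{eq:quadratic} and \eqref{eq:linear} in \eqref{eq:congruence}, we obtain $8\pi^2\varepsilon-\pi^2/6\in2\pi^2\Z$, that is, $\varepsilon\in\frac1{48}+\frac14\Z$.
\end{proof}

\section{The spectrum of the antiperiodic chain}\label{sec:spectrum}

Theorem \ref{thm:weights} confines the low-lying levels to a discrete set which does not depend on $\gamma$. To find which points of this set occur, and how often, we use the free fermion point.

\begin{lemma}\label{lem:free}
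Theorem \ref{thm:A} holds for $\gamma=\pi/2$.
\end{lemma}
\begin{proof}
The parity $\Pi:=\prod_j(-\sigma_j^z)$ commutes with $H_L$ and anticommutes with $U_L$. So the two signs of $U_L$ occur equally often, and it is enough to diagonalize $H_L$ and $U_L^2$ on an eigenspace $\Pi=\varpi$.

Let $c_j:=\big(\prod_{l<j}(-\sigma^z_l)\big)\sigma_j^-$ for $1\le j\le L$. We extend the spins and these fermions to all $j\in\Z$ by $\sigma_{j+L}^{\pm}=\sigma_j^{\mp}$ and $c_{j+L}=\varpi(-1)^jc_j^\dagger$. Then $c_{j+2L}=(-1)^Lc_j$, and on the eigenspace we have $c_j^\dagger c_{j+1}=\sigma_j^+\sigma_{j+1}^-$ for all $j$. Hence
\[
H_L=-\sum_{j=1}^{2L}\big(c_j^\dagger c_{j+1}+c_{j+1}^\dagger c_j\big).
\]
Taking iterated commutators shows that conjugation by $U_L^2$ sends $c_j^\dagger c_l$ to $c^\dagger_{j+2}c_{l+2}$ for all $j,l$.

For $m\in\Z/2L$, let $a_m:=(2L)^{-1/2}\sum_{j=1}^{2L}e^{-ij(\pi/2+\pi m/L)}c_j$. Then $\{a_m,a_n^\dagger\}=\delta_{mn}$, and $a_m^\dagger$ equals $a_{-m}$ up to a phase. So $a_1,\dots,a_{L-1}$ are independent fermions, $a_0$ and $a_L$ are Majorana modes, and
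\[
H_L=\sum_{m=1}^{L-1}4\sin\frac{\pi m}{L}\,\Big(a_m^\dagger a_m-\frac12\Big).
\]
The two Majorana modes adjust the parity, so every set of occupation numbers occurs exactly once in the eigenspace.

The lowest eigenvalue is $-2\cot(\pi/2L)=-4L/\pi+\pi/(3L)+O(L^{-3})$. As $e_\infty=-4/\pi$ and $v_F=4$, it has $X_L\to1/8$. Its eigenvector is unique in the eigenspace. It can be chosen with non-negative entries, because the off-diagonal entries of $H_L$ are non-positive, and so it is fixed by the permutation $U_L^2$. The operator $a_m^\dagger a_0$ fills the mode $m$ and multiplies the eigenvalue of $U_L^2$ by $e^{-2\pi im/L}$. For fixed $m$, the modes $m$ and $L-m$ each raise $X_L$ by $m/2+o(1)$, and they carry opposite momenta. The second expression in \eqref{eq:character} now gives the stated multiplicities.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
Let $\delta>0$ be smaller than $1/8$ and smaller than the distance from $K$ to $\frac18+\frac12\Z$. By Lemma \ref{lem:admissible} and Theorem \ref{thm:weights}, there is $L_0$ with the following property: for all $L\ge L_0$ and $\gamma\in I$, every eigenvalue of $X_L$ which is at most $K+1$ lies within $\delta$ of $\frac18+\frac14\Z$.

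Fix $L\ge L_0$ and an eigenspace of $U_L$, and note that it does not depend on $\gamma$. The ordered eigenvalues of $X_L$ on this eigenspace are continuous functions of $\gamma\in I$. Below $K+1$, they cannot cross the gaps between the $\delta$-neighbourhoods of the points of $\frac18+\frac14\Z$. So the number of eigenvalues in each neighbourhood which meets $(-\infty,K]$ is independent of $\gamma$. For large $L$, it is given by Lemma \ref{lem:free}. As $\delta$ and $I$ were arbitrary, the theorem follows.
\end{proof}

\section{The magnetic sector of the Ashkin--Teller chain}

We end by deducing Theorem \ref{thm:B}. The equivalence between the two chains is that of \cite{KNK}, and we only need to keep track of the boundary conditions.

\begin{proof}[Proof of Theorem \ref{thm:B}]
Let $L=2N$ with $N\ge2$. Put $E_j:=\sigma^x_j\sigma^x_{j+1}$ and $F_j:=\sigma_j^y\sigma_{j+1}^y$ for $1\le j\le L$, with antiperiodic boundary conditions. Then $H_L=-\sum_j(E_j+F_j+\Delta E_jF_j)$. These $4N$ involutions commute, except that $E_j$ anticommutes with $F_{j\pm1}$, with indices taken modulo $L$. The centre of the abstract algebra with these relations is generated by the four products
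\[
\prod_{j\text{ odd}}E_j,\qquad\prod_{j\text{ odd}}F_j,\qquad\prod_{j\text{ even}}E_j,\qquad\prod_{j\text{ even}}F_j .
\]
For each choice of their values there is one irreducible representation, of dimension $4^{N-1}$. The subspace $\mathcal H$ of the XXZ chain on which $\prod_j\sigma^x_j=\prod_j\sigma^y_j=1$ has this dimension, and the four values on it are $1,1,1,-1$.

On the magnetic sector of the Ashkin--Teller chain, the assignment
\[
E_{2n-1}\mapsto\sigma^z_n\sigma^z_{n+1},\qquad F_{2n-1}\mapsto\tau^z_n\tau^z_{n+1},\qquad E_{2n}\mapsto\tau^x_{n+1},\qquad F_{2n}\mapsto\sigma^x_{n+1}
\]
defines a representation with the same dimension and the same four values, and it sends $H_L$ to $H_N^{AT}$. Hence the magnetic sector has the same spectrum as the restriction of $H_{L}$ to $\mathcal H$.

We have $\prod_j\sigma_j^x=U_L^L$. Since $L$ is even, this operator acts by $e^{2\pi i(h-\bar h)}$ on the levels of Theorem \ref{thm:A}, so the first condition defining $\mathcal H$ selects $h-\bar h\in\Z$. The second condition then fixes the parity $\Pi$. As $U_L$ commutes with $H_L$ and reverses $\Pi$, it halves all the multiplicities. Theorem \ref{thm:B} now follows from Theorem \ref{thm:A}.
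\end{proof}

\end{document}
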